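\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\les}{\lesssim}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Adjoint restriction for arbitrary submanifolds]{Adjoint restriction estimates for arbitrary submanifolds in a dimension free range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42B10, 14P10}
\keywords{Restriction estimate, Knapp example, quadratic manifold, Strichartz estimate}

\begin{abstract}
We study the adjoint restriction operator of a compact smooth submanifold of any dimension and codimension, with no curvature assumption. For $p\le 6/5$ we show that Knapp's example determines the $L^p$-$L^q$ estimates up to the endpoint. For the graph of an arbitrary system of quadratic forms we obtain a necessary and sufficient condition when $p<4/3$. We also show that the Stein--Tomas exponent of such a graph is at most the value predicted by Knapp's example, rounded up to an even integer. Strichartz estimates are deduced as applications.
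\end{abstract}

\maketitle

\section{Introduction}

Let $S\subset\R^n$ be a compact smooth submanifold of dimension $d<n$, possibly with boundary, and let $\sigma$ be its surface measure. The adjoint restriction operator of $S$ is
\[Ef(x)=\int_S e^{ix\cdot\xi}f(\xi)\,d\sigma(\xi),\qquad x\in\R^n,\]
and the restriction problem asks for which $p,q$ one has
\begin{equation}\label{ext}
\|Ef\|_{L^q(\R^n)}\le C\|f\|_{L^p(\sigma)}.
\end{equation}
Zygmund \cite{Zy} solved it for the circle. For spheres the case $p=2$ is the theorem of Stein and Tomas \cite{To}, and proofs of the full conjectured range have recently been announced (see \cite{OAI,Chu}). For hypersurfaces with nonvanishing Gaussian curvature, Cho, Guo and Lee \cite{CGL} found the optimal $H^s$-$L^q$ estimates. These turn out to be dictated by two examples, Knapp's example and the constant function.

All of these results rest on curvature. Here we drop that assumption, and ask how much of \eqref{ext} is still dictated by Knapp's example.

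Let $K$ be a convex body. If $f=\chi_{S\cap K}$, then $|Ef|\ge\sigma(K)/2$ on an ellipsoid of volume comparable to $|K|^{-1}$. Hence, for $p>1$ and $q<\infty$, \eqref{ext} implies Oberlin's condition \cite{Ob}
\begin{equation}\label{ob}
\sigma(K)\le C|K|^a\quad\text{for all convex bodies }K\subset\R^n,
\end{equation}
with $a=p'/q$. Let $\alpha=\alpha(S)$ be the supremum of those $a\ge0$ for which \eqref{ob} holds. Then $\alpha\le d/n$, and \eqref{ext} requires $\alpha>0$ and
\begin{equation}\label{nec}
q\ge p'/\alpha .
\end{equation}

The sharp estimates in the literature for degenerate $S$ concern low dimensions or special classes. Curves are well understood \cite{Dr,Ch2,Sto}. Ikromov and M\"uller \cite{IM} settled the case $p=2$ for a large class of surfaces in $\R^3$ which includes the real analytic ones. Their exponent comes from an example of Knapp type, and it can be better than the one which Greenleaf's theorem \cite{Gr} gives in terms of the decay of $\widehat\sigma$. Surfaces in $\R^3$ with affine surface measure are treated in \cite{CKZ,Li}. In general dimension and codimension, Gressman \cite{G1} constructed a canonical measure which satisfies \eqref{ob} with the best possible exponent.

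Our first result identifies the critical line for every $S$, in a range of $p$ which depends on neither $d$ nor $n$.

\begin{thm}\label{main}
Let $S\subset\R^n$ be a compact smooth submanifold with $\alpha=\alpha(S)>0$, and let $p>1$. Then \eqref{ext} holds whenever
\[q>p'/\alpha\quad\text{and}\quad q>2\lceil 2/\alpha\rceil .\]
In particular, if $1<p\le6/5$, then \eqref{ext} holds for $q>p'/\alpha$ and fails for $q<p'/\alpha$.
\end{thm}

The second assertion follows from the first and \eqref{nec}, because $\lceil2/\alpha\rceil\le3/\alpha$.

\subsection*{\it Quadratic manifolds}
Let $Q=(Q_1,\dots,Q_k)$ be any $k$-tuple of real quadratic forms on $\R^d$, let $n=d+k$, and put
\[S_Q=\{(u,Q(u)):u\in[0,1]^d\}.\]
The estimate \eqref{ext} for $S_Q$ has been studied under nondegeneracy conditions on $Q$ by Christ \cite{Ch1} and Mockenhaupt \cite{Mo}, and for particular dimensions or families in \cite{GO,CMP,DV}. For these manifolds our method reaches $p=2$, and it also gives estimates on the critical line.

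\begin{thm}\label{quad}
Let $S=S_Q$, and suppose that $\alpha=\alpha(S_Q)>0$.
\begin{itemize}
\item[(i)] The estimate \eqref{ext} holds if $p>1$, $q>p'/\alpha$ and $q>2\lceil1/\alpha\rceil$.
\item[(ii)] Let $1<p<4/3$ and $q<\infty$. Then \eqref{ext} holds if and only if \eqref{ob} holds with $a=p'/q$.
\end{itemize}
\end{thm}

Let $q_c(S)$ be the Stein--Tomas exponent of $S$, that is, the infimum of those $q$ for which \eqref{ext} holds with $p=2$. The two theorems give
\[\frac2\alpha\le q_c(S)\le2\Big\lceil\frac2\alpha\Big\rceil,\qquad \frac2\alpha\le q_c(S_Q)\le2\Big\lceil\frac1\alpha\Big\rceil .\]
Thus Knapp's example gives $q_c(S_Q)$ with an error less than $2$ for every $Q$, and it gives the exact value whenever $1/\alpha$ is an integer.

\begin{rem}
It is natural to expect that $q>p'/\alpha$ is sufficient for all $p\le2$, so that $q_c(S)=2/\alpha$ for every $S$. We do not prove this. Our argument needs an even exponent $q$, and for non-quadratic $S$ it loses a further factor of $2$ in Lemma \ref{dist}.
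\end{rem}

\subsubsection*{Application to Strichartz estimates}
Let $\phi:\R^d\setminus\{0\}\to\R^k$ be smooth and homogeneous of degree $\gamma>0$. With $t\in\R^k$, we consider the scale invariant estimate
\begin{equation}\label{str}
\|e^{it\cdot\phi(D)}\varphi\|_{L^q(\R^{d+k})}\le C\big\||\xi|^s\widehat\varphi\big\|_{L^p(\R^d)},\qquad s=\frac d{p'}-\frac{d+k\gamma}q .
\end{equation}
Let $\alpha$ be the exponent of the graph of $\phi$ over $\{1/2\le|\xi|\le2\}$, and suppose that $\alpha>0$.

\begin{cor}\label{cor1}
Let $1<p\le6/5$. Then \eqref{str} holds for $p'/\alpha<q<\infty$ and fails for $q<p'/\alpha$.
\end{cor}

For $p=2$ the right hand side of \eqref{str} is the $\dot H^s$ norm of $\varphi$.

\begin{cor}\label{cor2}
Let $\phi=Q$ and $p=2$. Then \eqref{str} holds for $2\lceil1/\alpha\rceil<q<\infty$ and fails for $q<2/\alpha$. In particular, if $\alpha=d/(d+2k)$ and $d$ divides $2k$, then \eqref{str} holds for $2+4k/d<q<\infty$.
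\end{cor}

The largest possible value of $\alpha(S_Q)$ is $d/(d+2k)$. It is attained by the well curved manifolds of \cite{G1}. See \cite{CLMP} for a comparison of this property with other nondegeneracy conditions.

The proofs start from a classical device \cite{Zy,Ch2}: the $L^{2m}$ norm of $E\chi_A$ is controlled by the Jacobian of the map which adds $m$ points of $S$. We measure this Jacobian in frames adapted to the arbitrary set $A$. This bounds $\|E\chi_A\|_{2m}$ in terms of the $L^m$ norm of a nonoscillatory density $\rho$. A second family of frames, adapted to a level set of $\rho$, then produces a Knapp example. The frames come from Guth's visibility lemma \cite{Gu}. Our use of that lemma follows ideas of Zhang \cite{Zh} and of Gressman \cite{G2}, who applied it to Radon-like operators.

Section 2 contains the construction of the frames and two sublevel set estimates. Theorems \ref{main} and \ref{quad} are proved in Section 3, and the corollaries in Section 4. We write $B_R$ for the ball of radius $R$ about the origin of $\R^n$.

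\section{Preliminaries}

For a real matrix $D$ we set
\[[D]=\det(DD^t)^{1/2},\qquad \br D=\det(I+DD^t)^{1/2}=\br{D^t}.\]
Thus $[D]$ is the norm of the wedge product of the rows of $D$. If $[D]>0$, the ellipsoid $\{x:|D^tx|\le1\}$ has volume comparable to $[D]^{-1}$. Expanding the determinant gives
\begin{equation}\label{minors}
\br D^2=\sum_{D'}[D']^2,
\end{equation}
where $D'$ runs over the submatrices formed by a subset of the rows, and the empty subset contributes $1$. For square matrices $D_1,D_2$ we have
\begin{equation}\label{sum}
|\det(D_1+D_2)|\le\br{D_1}\br{D_2}.
\end{equation}
This follows by applying the Cauchy--Binet formula and the Cauchy--Schwarz inequality to $D_1+D_2=(I\ \ D_1)(D_2^t\ \ I)^t$.

A semialgebraic set has complexity at most $N$ if it is a Boolean combination of at most $N$ polynomial inequalities of degree at most $N$. No bound is placed on the coefficients. The complexity of a map is that of its graph. We use the following standard facts \cite{BCR}. Compositions, projections and cylindrical decompositions preserve bounded complexity. Up to a null set, the domain of a semialgebraic function $\pi$ is a union of boundedly many open sets, on each of which $\pi$ is analytic and
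\begin{equation}\label{alg}
P(z,\pi(z))=0,\qquad \partial_sP(z,\pi(z))\ne0
\end{equation}
for some polynomial $P(z,s)$ of bounded degree.

\subsection*{\it Frames adapted to a set}
We use Guth's visibility lemma \cite{Gu} (see also \cite{CV}) in the following form. Let $H$ cubes of a grid of side $\delta$ in $\R^d$ be given, and let $\mu\ge1$. Then there is a random nonzero polynomial of degree at most $C_d\,\mu H^{1/d}$ whose zero set $Z$ satisfies, for each of these cubes $b$,
\begin{equation}\label{vis}
\big|\{v\in\R^d:|v|\le1,\ s_b(v)\le1\}\big|\le\mu^{-d}.
\end{equation}
Here
\[s_b(v)=\delta^{1-d}\,\mathbb E\int_{Z\cap b}|v\cdot\mathbf n|\,d\mathcal H^{d-1},\]
and $\mathbf n$ is the unit normal to $Z$. The expectation is the mollification used in \cite{Gu,CV}, namely the average over a small ball of polynomials.

\begin{lem}\label{frames}
Let $A\subset\R^d$ be a compact set of positive measure, contained in a cube of side $\ell$. There are $d\times d$ matrices $L_u$, depending measurably on $u\in A$, with
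\[\det L_u=|A|,\qquad\|L_u\|\le C_d\,\ell,\]
which have the following property. Let $m\ge1$, $l\ge0$, and let $\pi:X\to\R^e$ be a semialgebraic map, where $X\subset(\R^d)^m\times[0,1]^l$. For $z=(u_1,\dots,u_m,y)$ in $X_A=X\cap(A^m\times[0,1]^l)$ put $\mathbf L_z=L_{u_1}\oplus\dots\oplus L_{u_m}\oplus I_l$. Then
\begin{equation}\label{fr1}
\int_{X_A}g(\pi(z))\,[d\pi(z)\mathbf L_z]\,dz\le C|A|^m\int_{\R^e}g
\end{equation}
for all Borel functions $g\ge0$. If $\pi$ takes values in $[-1,1]^e$, then
\begin{equation}\label{fr2}
\int_{X_A}\br{d\pi(z)\mathbf L_z}\,dz\le C|A|^m .
\end{equation}
The constant $C$ depends only on $d,m,l,e$ and the complexity of $\pi$.
\end{lem}

We call the $L_u$ the \emph{frames} of $A$.

\begin{proof}
Cover $A$ by $H$ grid cubes of side $\delta\le\ell$, each meeting $A$, with $H\delta^d\le2|A|$. Choose $\mu$ so large that $\Delta=\mu H^{1/d}$ satisfies $\Delta\delta\ge\ell$, and take $Z$ as in \eqref{vis}. Let $\kappa=\lceil\Delta\delta/\ell\rceil$. We add to $Z$ those hyperplanes of the refined grid of side $\delta/\kappa$ which meet one of the cubes. There are $O(\Delta)$ of them, so $Z$ still has degree $O(\Delta)$, and now $s_b(v)\ge\kappa|v|$. Consequently the symmetric convex body $\{s_b\le\Delta\delta\}$ lies in the ball of radius $\ell$. By \eqref{vis} its volume is at most $(\Delta\delta/\mu)^d\le2|A|$.

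By John's theorem this body lies in a centered ellipsoid of volume $O(|A|)$ and diameter $O(\ell)$. Since $|A|\le\ell^d$, we may lengthen the axes until the volume is comparable to $|A|$, keeping the diameter $O(\ell)$. Assign to each $u\in A$ one cube $b$ containing it. We obtain $L_u$ with $\det L_u=|A|$, $\|L_u\|\les\ell$ and
\[s_b(L_uv)\gtrsim\Delta\delta|v|,\qquad v\in\R^d.\]

Define a measure $\nu_u$ on the unit sphere of $\R^d$ by
\[\int\psi\,d\nu_u=\Delta^{-1}\delta^{-d}\,\mathbb E\int_{Z\cap b}\psi(\mathbf n)\,d\mathcal H^{d-1}.\]
Let $\nu_z$ be the measure on $\R^{md+l}$ obtained by placing $\nu_{u_i}$ in the $i$th factor, for each $i$, and adding unit masses at the last $l$ coordinate vectors. Then
\[\int|v\cdot\mathbf L_z^tw|\,d\nu_z(w)\gtrsim|v|,\qquad v\in\R^{md+l}.\]
Let $\eta$ be a wedge product of fewer than $md+l$ vectors, and let $v$ be a unit vector orthogonal to them. Since $|\eta\wedge w|\ge|\eta||v\cdot w|$, we get $\int|\eta\wedge\mathbf L_z^tw|\,d\nu_z(w)\gtrsim|\eta|$. We may assume that $j=md+l-e\ge0$, since otherwise $[d\pi\mathbf L_z]=0$. Applying the last inequality $j$ times gives
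\begin{equation}\label{wedge}
[d\pi\,\mathbf L_z]\les|A|^m\int|\det(d\pi,w_1,\dots,w_j)|\,d\nu_z(w_1)\cdots d\nu_z(w_j).
\end{equation}

Expand the right hand side according to the summands of $\nu_z$. If some $w_i$ is one of the last $l$ coordinate vectors, we append the corresponding coordinate of $y$ to $\pi$, and we multiply $g$ by $\chi_{[0,1]}$ in the new variable. So it is enough to treat a term in which each $w_i$ is distributed according to $\nu_{u_{a_i}}$, with $a_i\in\{1,\dots,m\}$. Let $Z_1,\dots,Z_j$ be independent copies of $Z$. Apart from the factor $|A|^m$, the integral of this term against $g(\pi)$ is at most
\[\Delta^{-j}\delta^{-dj}\,\mathbb E\int_{X\times Z_1\times\dots\times Z_j}g(\pi(z))\,\mathcal J(z,\zeta)\prod_{i=1}^j\chi_{[-\delta,\delta]^d}(u_{a_i}-\zeta_i)\,dz\,d\zeta .\]
Here $\mathcal J=|\det(d\pi(z),\mathbf n(\zeta_1),\dots,\mathbf n(\zeta_j))|$, with $\mathbf n(\zeta_i)$ placed in the $a_i$th factor. This is exactly the Jacobian of the map
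\[(z,\zeta_1,\dots,\zeta_j)\mapsto(\pi(z),u_{a_1}-\zeta_1,\dots,u_{a_j}-\zeta_j),\]
whose domain and target have the same dimension.

Take $Z_i$ to be the zero set of a squarefree polynomial $P_i$. After discarding null sets and splitting $X$ into boundedly many pieces, we may assume that $\nabla P_i(\zeta_i)\ne0$ and that each component of $\pi$ satisfies \eqref{alg}. A preimage of $(s,\tau_1,\dots,\tau_j)$ with $\mathcal J\ne0$ is determined by $z$. This $z$ is a nondegenerate solution of $e$ polynomial equations of bounded degree together with the $j$ equations $P_i(u_{a_i}-\tau_i)=0$. By B\'ezout's theorem there are $O(\Delta^j)$ such solutions. The area formula now bounds the displayed integral by $C\int g$, which proves \eqref{fr1}.

Finally, \eqref{fr2} follows from \eqref{minors} if we apply \eqref{fr1} to each subset of the components of $\pi$, with $g$ the characteristic function of a cube.
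\end{proof}

\subsection*{\it Sublevel set estimates}
The next lemma says that a semialgebraic set of small measure carries bounded coordinates with a large Jacobian. For $V\subset\R^n\times\R^d$ we write $V_\xi=\{u:(\xi,u)\in V\}$.

\begin{lem}\label{coord}
Let $V\subset\R^n\times[0,1]^d$ be semialgebraic, let $0<v\le1$, and suppose that $|V_\xi|\le v$ for all $\xi$. For each $\epsilon>0$ there is a semialgebraic map $\Lambda:V\to[0,1]^d$ such that
\[|\det\partial_u\Lambda(\xi,u)|\ge v^{\epsilon-1}\quad\text{for almost all }(\xi,u)\in V.\]
The complexity of $\Lambda$ is bounded in terms of $n,d,\epsilon$ and the complexity of $V$.
\end{lem}

\begin{proof}
Fix an integer $M\ge d/\epsilon$ and a number $0<\lambda\le1$. We show by induction on $d$, for all $v>0$, that one can achieve
\[|\det\partial_u\Lambda|\ge\lambda^d/\max(v,\lambda^M).\]
The lemma then follows by taking $\lambda=v^{1/M}$. For $d=0$ the determinant is $1$, and $v\ge1$ unless $V$ is empty.

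Let $d\ge1$ and write $u=(u',u_d)$. Up to a null set, $V$ is a disjoint union of boundedly many bands
\[\{(\xi,u')\in V',\ \ h(\xi,u')<u_d<h(\xi,u')+w(\xi,u')\},\]
where $0<w\le1$. On each band we set $\Lambda_d=(u_d-h)/w$. Where $w\le\lambda^M$, we take $\Lambda=(u',\Lambda_d)$, and the determinant is at least $\lambda^{-M}$. For $0\le i<M$, the part of $V'$ on which $\lambda^{i+1}<w\le\lambda^i$ has slices of measure at most $v\lambda^{-i-1}$. There the induction hypothesis provides a map $\Lambda'(\xi,u')$, and $\Lambda=(\Lambda',\Lambda_d)$ satisfies
\[|\det\partial_u\Lambda|\ge\frac{\lambda^{d-1}\lambda^{-i}}{\max(v\lambda^{-i-1},\lambda^M)}\ge\frac{\lambda^d}{\max(v,\lambda^M)}.\qedhere\]
\end{proof}

For a cube $U\subset[0,1]^d$ and a continuous map $\Gamma:U\to\R^n$ we put
\[\omega(t)=\omega_\Gamma(t)=\sup\big\{|\Gamma^{-1}(K)|:K\subset\R^n\text{ a convex body},\ |K|\le t\big\}.\]
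Cutting $K$ by parallel hyperplanes shows that $\omega(jt)\le j\,\omega(t)$ for positive integers $j$. Condition \eqref{ob} corresponds to $\omega(t)\les t^a$.

\begin{lem}\label{sub1}
Let $\Gamma:U\to\R^n$ be a polynomial map, and let $L_u$ be the frames of a compact set $A\subset U$. Let $T$ be an $n\times n$ matrix with $\det T>0$. Then, for $0<\epsilon<1$,
\[\int_A\br{T^td\Gamma(u)L_u}^{-1}\,du\le C\,\omega(1/\det T)^{1-\epsilon},\]
where $C$ depends only on $n,d,\epsilon$ and the degree of $\Gamma$.
\end{lem}

\begin{proof}
Let $\Theta=T^t\Gamma$ and $v=\omega(1/\det T)$. The set
\[V=\{(\xi,u):u\in U,\ \xi-\Theta(u)\in[0,1]^n\}\]
has slices of measure at most $v$, because the preimage of a unit cube under $T^t$ is convex and has volume $1/\det T$. Let $\Lambda$ be given by Lemma \ref{coord}. On $U\times[0,1]^n$ consider the map
\[(u,y)\mapsto\big(\Theta(u)+y,\ \Lambda(\Theta(u)+y,u)\big).\]
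Its Jacobian equals $|\det\partial_u\Lambda|$, which is at least $v^{\epsilon-1}$ almost everywhere. On the other hand, the map is the sum of $(\Theta(u),0)$ and
\[\Psi(u,y)=\big(y,\ \Lambda(\Theta(u)+y,u)\big)\in[0,1]^{n+d}.\]
Put $\mathbf L=L_u\oplus I_n$. Since $\det\mathbf L=|A|$, \eqref{sum} gives
\[|A|\,v^{\epsilon-1}\le\br{d\Theta\,L_u}\br{d\Psi\,\mathbf L}.\]
Divide by $\br{d\Theta\,L_u}$, integrate over $A\times[0,1]^n$, and apply \eqref{fr2} to $\Psi$.
\end{proof}

For quadratic manifolds there is a more efficient estimate. The Knapp example is no longer the preimage of a cube under $T^t\Gamma$. It is built from the geometric mean of two ellipsoids.

\begin{lem}\label{sub2}
Let $\Gamma(u)=(u,Q(u))$ on $[0,1]^d$, and let $\det T>0$. Suppose that $\br{T^td\Gamma(u)}\le C_1/\lambda$ on a compact set $A'\subset[0,1]^d$ with $|A'|=\lambda>0$. Then
\[\lambda\le C\,\omega(1/\det T),\]
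where $C$ depends only on $n$ and $C_1$.
\end{lem}

\begin{proof}
Write $D(u)=T^td\Gamma(u)$, and let $\Pi(u)$ be the orthogonal projection of $\R^d\times\R^n$ onto the graph of $D(u)$. The entries of $\Pi$ are rational functions of bounded degree with values in $[-1,1]$. By \eqref{fr2}, applied to the set $A'$, there is a point $u\in A'$ whose frame $M$ satisfies $\det M=\lambda$, $\|M\|\les1$ and
\begin{equation}\label{dPi}
\|\partial_{Mv}\Pi(u)\|\les|v|,\qquad v\in\R^d.
\end{equation}
Fix this $u$. Put $D=D(u)$ and $P=(I+D^tD)^{-1/2}$. Then
\[\|P\|\le1,\qquad|(Pw,DPw)|=|w|,\qquad\det P=\br D^{-1}\ge\lambda/C_1 .\]

Define a Euclidean norm on $\R^k$ by
\[\|\zeta\|_*=\dist\big(T^t(0,\zeta),D\R^d\big).\]
The linear map $(w,\zeta)\mapsto Dw+T^t(0,\zeta)$ has determinant $\det T$. Therefore
\begin{equation}\label{vol}
|\{\zeta:\|\zeta\|_*\le1\}|\sim\frac{\det(D^tD)^{1/2}}{\det T}\le\frac1{\det P\,\det T}.
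\end{equation}

We write $Q(v,w)$ for the symmetric bilinear map associated with $Q$. Differentiating the identity $\Pi(u)(w,D(u)w)=(w,D(u)w)$ in the direction $v$ gives
\[(\partial_v\Pi)(w,Dw)=(I-\Pi)\big(0,\,T^t(0,2Q(v,w))\big).\]
The length of the right hand side is the distance from $(0,T^t(0,2Q(v,w)))$ to the graph of $D$, and this is at least $2\|Q(v,w)\|_*$. Hence \eqref{dPi} yields
\begin{equation}\label{bil}
\|Q(Mv,Pw)\|_*\les|v||w|.
\end{equation}

Choose a basis $e_1,\dots,e_d$ of $\R^d$, of determinant $\pm1$, in which the images of the unit ball under $M$ and $P$ are both diagonal. Let their semiaxes be $a_ie_i$ and $b_ie_i$. By \eqref{bil} and the symmetry of $Q$,
\[a_ib_j\|Q(e_i,e_j)\|_*\les1\qquad\text{and}\qquad a_jb_i\|Q(e_i,e_j)\|_*\les1.\]
Let $\mathcal E=\{\sum_iv_i\sqrt{a_ib_i}\,e_i:|v|\le1\}$. The geometric mean of the two bounds shows that $\|Q(v)\|_*\les1$ for $v\in\mathcal E$. Moreover $\mathcal E$ has bounded diameter, and
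\[|\mathcal E|\sim(\lambda\det P)^{1/2}\gtrsim\lambda .\]
Thus the graph of $Q$ over $\mathcal E$ lies in the convex body $\mathcal E\times\{\|\zeta\|_*\le C\}$. By \eqref{vol} this body has volume at most
\[C\Big(\frac\lambda{\det P}\Big)^{1/2}\frac1{\det T}\les\frac1{\det T}.\]
Let $u_0$ be the center of $[0,1]^d$. For a small constant $c$ we have $u_0+c\mathcal E\subset[0,1]^d$. The graph of $Q$ over this set is the image of the graph over $c\mathcal E$ under a volume preserving affine map. Hence $\omega(C/\det T)\ge|c\mathcal E|\gtrsim\lambda$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{quad}}

For $\Gamma:U\to\R^n$ we write
\[E_\Gamma f(x)=\int_Ue^{ix\cdot\Gamma(u)}f(u)\,du .\]
Assume first that $\Gamma$ is a polynomial map. Let $A\subset U$ be a compact set of positive measure, with frames $L_u$ given by Lemma \ref{frames} for $\ell=1$. We define
\[\mathcal C_u=\{x\in\R^n:|L_u^td\Gamma(u)^tx|\le1\},\qquad A_x=\{u\in A:x\in\mathcal C_u\},\]
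and
\[\rho(x)=|A_x|/|A|.\]
Thus $A_x$ is the set where the phase $x\cdot\Gamma$ is stationary at the scale of the frames. The first lemma shows that $|A|^2\rho$ can stand in for $|E_\Gamma\chi_A|^2$ in integer moments. In this lemma and the next, the constants depend on $\Gamma$ only through its degree.

\begin{lem}\label{even}
Let $m$ be a positive integer and let $|f|\le\chi_A$. Then, for all $R>0$,
\[\int_{B_R}|E_\Gamma f|^{2m}\les|A|^{2m}\int_{B_R}\rho^m .\]
\end{lem}

\begin{proof}
For $z=(u_1,\dots,u_m,y)\in A^m\times[0,1]^n$ put
\[\pi(z)=\Gamma(u_1)+\dots+\Gamma(u_m)+y/R,\qquad J(z)=[d\pi(z)\mathbf L_z]>0.\]
The ellipsoid $\{x:|(d\pi\,\mathbf L_z)^tx|\le1\}$ is contained in $B_R\cap\mathcal C_{u_1}\cap\dots\cap\mathcal C_{u_m}$. By Fubini's theorem it follows that
\begin{equation}\label{Jinv}
\int J^{-1}\,dz\les\int_{B_R}|A_x|^m\,dx=|A|^m\int_{B_R}\rho^m .
\end{equation}
Let $h$ be the push-forward of the measure $f(u_1)\cdots f(u_m)\,dz$ under $\pi$. For $g\in C_c(\R^n)$, the Cauchy--Schwarz inequality, \eqref{fr1} and \eqref{Jinv} give
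\[\Big|\int g\,dh\Big|^2\le\int|g(\pi)|^2J\,dz\int J^{-1}\,dz\les\|g\|_2^2\,|A|^{2m}\int_{B_R}\rho^m .\]
So $h\in L^2$, and $\|h\|_2^2\les|A|^{2m}\int_{B_R}\rho^m$. Finally,
\[\int e^{ix\cdot\xi}\,dh(\xi)=(E_\Gamma f(x))^m\int_{[0,1]^n}e^{ix\cdot y/R}\,dy,\]
and the last integral has modulus comparable to $1$ on $B_R$. The lemma follows from Plancherel's theorem.
\end{proof}

The second lemma bounds the level sets of $\rho$ by Knapp examples.

\begin{lem}\label{dist}
Let $W\subset\R^n$ be a compact set of positive measure on which $\rho\ge r>0$. Then, for $0<\epsilon<1$,
\begin{equation}\label{d1}
r^2|A|\le C_\epsilon\,\omega(1/|W|)^{1-\epsilon}.
\end{equation}
If $U=[0,1]^d$ and $\Gamma(u)=(u,Q(u))$, then
\begin{equation}\label{d2}
r|A|\le C\,\omega(1/|W|).
\end{equation}
\end{lem}

\begin{proof}
Let $T_x$ be the frames of $W$, so that $\det T_x=|W|$, and put
\[J(x,u)=\br{T_x^td\Gamma(u)L_u}.\]
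For fixed $u$, the linear map $x\mapsto L_u^td\Gamma(u)^tx$ is bounded by $1$ on $\mathcal C_u$. So \eqref{fr2}, applied to the set $W$, gives $\int_{W\cap\mathcal C_u}J(x,u)\,dx\les|W|$. Integrating in $u\in A$, we find a point $x\in W$ such that
\begin{equation}\label{goodx}
\int_{A_x}J(x,u)\,du\les|A|.
\end{equation}
By the Cauchy--Schwarz inequality and Lemma \ref{sub1},
\[(r|A|)^2\le|A_x|^2\le\int_{A_x}J(x,u)\,du\int_AJ(x,u)^{-1}\,du\les|A|\,\omega(1/|W|)^{1-\epsilon}.\]
This is \eqref{d1}.

We turn to \eqref{d2}. By \eqref{goodx} and Chebyshev's inequality, $J(x,u)\les1/r$ on a compact set $A'\subset A_x$ of measure $r|A|/3$. Write $D=T_x^td\Gamma(u)$. Since $\|L_u\|\les1$,
\[|A|\br D=\det\big(L_u^tL_u+(DL_u)^tDL_u\big)^{1/2}\les\br{DL_u}=J(x,u).\]
Hence $\br D\les1/(r|A|)$ on $A'$, and Lemma \ref{sub2} gives \eqref{d2}.
\end{proof}

To pass from local to global estimates we use Tao's $\epsilon$-removal argument \cite{Ta}. Since there is no curvature at our disposal, we include the details.

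\begin{lem}\label{remove}
Let $\Gamma:[0,1]^d\to\R^n$ be smooth, with $\omega(t)\les t^a$ for some $a>0$. Let $1<p\le2$ and $p'\le q<\infty$. Suppose that
\begin{equation}\label{local}
\|E_\Gamma f\|_{L^q(B_R)}\le C_\epsilon R^\epsilon\|f\|_p
\end{equation}
for all $R\ge1$ and $\epsilon>0$. Then $E_\Gamma$ is bounded from $L^p$ to $L^{q_1}(\R^n)$ for every $q_1>q$.
\end{lem}

\begin{proof}
We first show that there is $c>0$ such that
\begin{equation}\label{decay}
|E_\Gamma\chi_b(x)|\les|x|^{-c}\quad\text{for all cubes }b\subset[0,1]^d.
\end{equation}
Let $\lambda=|x|$ be large and put $h=\lambda^{-a/(2d)}$. Up to a set of measure $O(h)$, $b$ is a union of cubes $b'$ of side $h$. If $\beta$ is the oscillation of $x\cdot\Gamma$ on $b'$, then $\Gamma(b')$ lies in a box of volume $O(\beta/\lambda)$. So $h^d\les(\beta/\lambda)^a$, that is, $\beta\gtrsim\lambda^{1/2}$. On $b'$ the phase differs by $O(\lambda^{-1})$ from its Taylor polynomial of a fixed degree $N$. Van der Corput's estimate for polynomial phases \cite[Proposition 2.1]{SW} bounds the mean of $e^{ix\cdot\Gamma}$ over $b'$ by $C\lambda^{-1/(2N)}$. This proves \eqref{decay}.

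Next let $x_1,\dots,x_J$ be $R^{C_0}$-separated points, where $J\le R$ and $C_0$ is a large constant. We claim that
\begin{equation}\label{sparse}
\sum_{j=1}^J\|E_\Gamma f\|_{L^q(x_j+B_R)}^q\le C_\epsilon R^\epsilon\|f\|_p^q .
\end{equation}
Partition $[0,1]^d$ into congruent cubes $b$ of side comparable to $R^{-n-1}$. Let $f_j$ be the function which on each $b$ equals the mean of $e^{ix_j\cdot\Gamma}f$ over $b$. Then
\[|E_\Gamma f(x_j+x)-E_\Gamma f_j(x)|\les R^{-n}\|f\|_1,\qquad x\in B_R.\]
If $C_0$ is large, \eqref{decay} shows that the mean of $e^{i(x_j-x_{j'})\cdot\Gamma}$ over each $b$ is $O(1/J)$ for $j\ne j'$. By Schur's test, $\sum_j\|f_j\|_2^2\les\|f\|_2^2$. Interpolating with $\max_j\|f_j\|_1\le\|f\|_1$ gives $\sum_j\|f_j\|_p^{p'}\les\|f\|_p^{p'}$. Since $q\ge p'$, \eqref{sparse} follows from \eqref{local}.

We now use the covering lemma \cite[Lemma 3.3]{Ta}. Given $C_0$ and a positive integer $M$, any union $X$ of $H$ unit cubes can be covered by $O(MH^{1/M})$ families of balls. Each family consists of $J\le H$ balls of a common radius $r$, where $1\le r\les H^{C(M,C_0)}$, and their centers are $(Jr)^{C_0}$-separated. Apply \eqref{sparse} with $R=Jr$ to each family, taking first $M$ large and then $\epsilon$ small. We obtain
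\[\int_X|E_\Gamma f|^q\le C_\eta H^\eta\|f\|_p^q\quad\text{for every }\eta>0.\]
Let $I$ run over the unit cubes of the integer lattice. The $H$th largest of the numbers $\|E_\Gamma f\|_{L^q(I)}$ is then $O(H^{(\eta-1)/q}\|f\|_p)$. So these numbers have $\ell^{q_1}$ norm $O(\|f\|_p)$. Since $E_\Gamma f$ has Fourier support in a fixed ball,
\[\|E_\Gamma f\|_{L^\infty(I)}\les\sum_{I'}(1+\dist(I,I'))^{-n-1}\|E_\Gamma f\|_{L^q(I')},\]
and the lemma follows from Young's inequality.
\end{proof}

\subsubsection*{Proof of Theorem \ref{main} and of Theorem \ref{quad} (i)}
Put $\theta=2$ in the general case and $\theta=1$ in the quadratic case. Let
\[m=\lceil\theta/\alpha\rceil,\qquad p_0'=2m\alpha,\]
so that $2\le p_0'\le2m$. Using finitely many charts, we may replace $E$ by $E_\Gamma$, where $\Gamma:[0,1]^d\to\R^n$ is smooth and $\omega_\Gamma(t)\les t^a$ for every $0<a<\alpha$. In the quadratic case we take $\Gamma(u)=(u,Q(u))$.

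We prove \eqref{local} with $(p,q)=(p_0,2m)$. Let $R\ge2$. Below, $\epsilon$ denotes an arbitrarily small positive number, which may change from line to line. We have
\begin{equation}\label{omega}
\omega_\Gamma(t)\les R^\epsilon t^\alpha\quad\text{for }t\ge|B_R|^{-1}.
\end{equation}

In the general case we first reduce to polynomials. Divide $[0,1]^d$ into $O(R^{d\epsilon})$ cubes $U$ of side at most $R^{-\epsilon}$. On each of them $\Gamma$ differs by $O(R^{-n})$ from a Taylor polynomial $\Gamma_U$ whose degree depends only on $n$ and $\epsilon$. Expanding $e^{ix\cdot(\Gamma-\Gamma_U)}$ in a power series for $x\in B_R$, we see that it suffices to prove \eqref{local} for $E_{\Gamma_U}$, uniformly in $U$. If $K$ is a convex subset of a fixed ball, its $O(R^{-n})$-neighborhood has volume $O(|K|+R^{-n})$. So $\Gamma_U:U\to\R^n$ also satisfies \eqref{omega}.

In both cases we may therefore assume that $\Gamma$ is a polynomial map of bounded degree which satisfies \eqref{omega}. Let $A\subset U$ be compact. Applying Lemma \ref{dist} to compact subsets of $\{x\in B_R:\rho(x)\ge r\}$, we get
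\[|\{x\in B_R:\rho(x)\ge r\}|\les R^\epsilon(r^\theta|A|)^{-1/\alpha}\le R^\epsilon r^{-m}|A|^{-1/\alpha}\]
for $0<r\le1$. The set where $\rho\le R^{-n}$ contributes $O(1)$ to $\int_{B_R}\rho^m$. Summing over dyadic $r\in[R^{-n},1]$ gives
\[\int_{B_R}\rho^m\les R^\epsilon|A|^{-1/\alpha}.\]
Hence, by Lemma \ref{even},
\begin{equation}\label{restricted}
\|E_\Gamma f\|_{L^{2m}(B_R)}\les R^\epsilon|A|^{1-\frac1{2m\alpha}}=R^\epsilon|A|^{1/p_0}\quad\text{if }|f|\le\chi_A .
\end{equation}
By inner regularity this holds for all measurable $A$.

Now let $\|f\|_{p_0}=1$. For a large constant $C$, the part of $f$ where $|f|\notin[R^{-C},R^C]$ has $L^1$ norm $O(R^{-n})$, so it is negligible. The rest is a sum of $O(\log R)$ pieces on each of which $|f|$ is constant up to a factor of $2$. Applying \eqref{restricted} to each piece proves \eqref{local}.

By Lemma \ref{remove}, \eqref{ext} holds for $p=p_0$ and all $q>2m$. By H\"older's inequality it holds for $p\ge p_0$ and $q>2m$. For $1<p<p_0$, interpolation with the trivial $L^1$-$L^\infty$ bound gives all $q>2mp'/p_0'=p'/\alpha$. \qed

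\subsubsection*{Proof of Theorem \ref{quad} (ii)}
Necessity was shown in the introduction. Suppose that \eqref{ob} holds with $a=p'/q$. Then $a<1$, and $\omega(t)\les t^a$ for $\Gamma(u)=(u,Q(u))$. By \eqref{d2},
\[|\{x\in\R^n:\rho(x)\ge r\}|\les(r|A|)^{-1/a}.\]
Let $m=\lfloor1/a\rfloor+1$. Since $m>1/a$ and $\rho\le1$, we have $\int_{\R^n}\rho^m\les|A|^{-1/a}$. Letting $R\to\infty$ in Lemma \ref{even}, we find that $E$ maps the Lorentz space $L^{p_0,1}$ to $L^{2m}$, where $p_0'=2ma$. Real interpolation with the $L^1$-$L^\infty$ bound gives \eqref{ext} on the line $q=p'/a$ for all $p'>p_0'$; note that $p\le q$ there. Since $p_0'\le2+2a<4$, this includes every $p<4/3$. \qed

\section{Strichartz estimates: Proofs of Corollaries}

Let $S$ be the graph of $\phi$ over $\{1/2\le|\xi|\le2\}$. We show that \eqref{str} and \eqref{ext} are equivalent for $1<p\le2$ and $q<\infty$.

Taking $\widehat\varphi$ supported in the annulus shows that \eqref{str} implies \eqref{ext}. Conversely, suppose that \eqref{ext} holds. Then $q>2$ by \eqref{nec}. Let $\varphi=\sum_j\varphi_j$ be a Littlewood--Paley decomposition, with $\widehat{\varphi_j}$ supported in $\{2^{j-1}\le|\xi|\le2^{j+1}\}$. By the homogeneity of $\phi$, \eqref{ext} gives
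\[\|e^{it\cdot\phi(D)}\varphi_j\|_q\les2^{j(d-\frac dp-\frac{d+k\gamma}q)}\|\widehat{\varphi_j}\|_p=2^{js}\|\widehat{\varphi_j}\|_p .\]
Apply the Littlewood--Paley inequality in $x$ and then Minkowski's inequality. Since $p\le2\le q$, we obtain
\[\|e^{it\cdot\phi(D)}\varphi\|_q\les\Big(\sum_j2^{2js}\|\widehat{\varphi_j}\|_p^2\Big)^{1/2}\les\big\||\xi|^s\widehat\varphi\big\|_p,\]
which is \eqref{str}.

\subsubsection*{Proof of Corollary \ref{cor1}}
This now follows from Theorem \ref{main}. \qed

\subsubsection*{Proof of Corollary \ref{cor2}}
The graphs of $Q$ over any two cubes with sides parallel to the axes are affinely equivalent. The annulus contains one such cube and is contained in another. Hence $S$ and $S_Q$ have the same exponent $\alpha$, and they satisfy \eqref{ext} for the same $p,q$. The first assertion follows from Theorem \ref{quad} (i) and \eqref{nec}. For the second, note that $1/\alpha=1+2k/d$ is then an integer. \qed

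\end{document}
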